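\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\tF}{\tilde{\mathcal F}}
\newcommand{\Car}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\stat}[1]{\vspace{0.15in}\noindent{\bf #1}}

\title{\bf Germs of holomorphic foliations that determine their extension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We study the uniqueness of the extension of a germ of plane holomorphic foliation to a projective surface. On every smooth projective surface we find a foliation which is determined by one of its singularities: any foliation of a projective surface with a formally equivalent singularity is its pull-back by a rational map. In particular, there are germs that extend to algebraic surfaces but cannot be defined by polynomial equations in any system of coordinates. The proof is by reduction modulo large primes.
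\end{abstract}

\section{\bf Introduction}

A germ of singular holomorphic foliation at $0\in\mathbb C^2$ is {\bf algebraic-like} if it is equivalent to a germ of a foliation of some smooth projective surface, and {\bf polynomial} if this surface can be taken to be $\mathbb P^2$. Our problem is the following: on which surfaces, and in which foliations, does a given germ occur? Its first instance is to decide whether every algebraic-like germ is polynomial.

The simplest singularities keep no trace of their origin. A hyperbolic singularity is linearizable, by Poincar\'e's theorem, so it is polynomial whatever the surface on which it was found.

Both notions have been studied. Genzmer and Teyssier \cite{G-T} showed that there are saddle-nodes without algebraic models, and Calsamiglia and Sad \cite{C-S} found non-polynomial germs that are regular after one blow-up. Ram\'\i rez \cite{RA} gave an explicit germ which is not algebraic-like. These arguments rest on the fact that an algebraic foliation depends on finitely many parameters. Since this holds on every surface, they cannot distinguish $\mathbb P^2$ from other surfaces. The positive results concern germs with a meromorphic first integral: see Cerveau and Mattei \cite{C-M}, Casale \cite{CA}, Calsamiglia and Sad \cite{C-S}, and Genzmer and Mol \cite{G-M}. In \cite{C-S} it is asked, for germs of that kind, whether ``algebraic-like'' can be improved to ``polynomial''. As far as we know, no germ of any kind was known to separate the two notions.

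We show that they are different, and that a single singularity may in fact remember the whole foliated surface.

\stat{Theorem 1.} Let $S$ be a smooth complex projective surface and $s\in S$. There is a foliation $\F$ of $S$, singular at $s$, with the following property. If a foliation $\tF$ of a smooth projective surface $\tilde S$ has a germ which is formally equivalent to the germ of $\F$ at $s$, then $\tF=\pi^*\F$ for some dominant rational map $\pi:\tilde S\dashrightarrow S$.

\stat{Corollary.} If $S$ is not rational, the germ of $\F$ at $s$ is algebraic-like and is not equivalent, even formally, to a polynomial germ. Moreover, no countable collection of projective surfaces carries all the algebraic-like germs.

\vspace{0.15in}
Indeed, a surface dominated by $\mathbb P^2$ is rational, by Castelnuovo's theorem. And a given surface dominates only countably many abelian surfaces, since these are quotients of its Albanese variety.

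The foliation $\F$ is any generic member of a linear family described in Section 2. On the blow-up $X$ of $S$ at $s$, it has a radial singularity $o$ on the exceptional divisor $D$. After blowing up $o$ to a curve $E$, it is regular along $D\cup E$ and transverse to both curves at their common point. There the leaves define a {\bf holonomy} germ $h:D\to E$. This one power series is the only invariant that we use.

\stat{Theorem 2.} Let $\F$ be generic. Let $\tF$ be a foliation of a smooth projective surface $\tilde X$ with a radial singularity $\tilde o$ whose holonomy, in some algebraic local coordinates, is $h$. Then $(\F,o)$ and $(\tF,\tilde o)$ are conjugated by a map whose components are algebraic functions.

\stat{Theorem 3.} Let $\F$ be generic. If $\pi_1,\pi_2:\Sigma\dashrightarrow X$ are dominant rational maps from a projective surface and $\pi_1^*\F=\pi_2^*\F$, then $\pi_1=\pi_2$.

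\vspace{0.15in}
Theorems 1 and 3 also show that two such generic foliations with formally equivalent germs are birationally conjugated.

The idea for Theorem 2 is as follows. Modulo a prime $p$, a foliation has a canonical invariant curve, the $p$-divisor \cite{ME}, and a companion foliation, the Cartier transform \cite{M-P}. In our case the $p$-divisor has degree $O(p)$ and $p+2$ branches at $o$. It carries three canonical rational functions, whose $n$-jets depend on the jet of the foliation of order about $np^2$. We prove that equality of the holonomies gives a conjugacy modulo $p$ up to order $p^3/2$. For this we use liftings of Frobenius, in a way reminiscent of the canonical subgroup of an ordinary elliptic curve \cite{K2}. This order is enough to identify the two $p$-divisors algebraically. An auxiliary polynomial, as in the algebraicity theorems of Chudnovsky, Andr\'e and Bost (see \cite{BO}), then passes from the curves to the surfaces.

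Our examples have transcendental coefficients and need two blow-ups. We do not know whether there are examples over $\overline{\mathbb Q}$, or regular after one blow-up, and we make no claim about the special class of germs with a meromorphic first integral.

In Section 2 we construct $\F$ and deduce Theorem 1 from the other two. Sections 3 to 7 prove Theorem 2. Section 8, which depends only on Section 2, proves Theorem 3.

\section{\bf Preliminaries}

A formal vector field $v$ in the variables $(x,y)$ is {\bf radial} if its linear part is $R=x\partial_x+y\partial_y$ and $v(0)=0$. After the blow-up $y=xt$, with exceptional divisor $E=\{x=0\}$, its foliation is defined by
$$
w=\partial_x+a\,\partial_t \qquad\text{or}\qquad \omega=dt-a\,dx,\qquad\text{where } a=v(t)/v(x).
$$
If $v$ has coefficients in a ring $A$, then $a\in A[t][[x]]$. In characteristic zero, the first integral of $w$ which equals $t$ on $E$, and the holonomy, are
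\begin{equation}\label{int}
I=\sum_{j\ge0}\frac{(-x)^j}{j!}\,w^j(t),\qquad h(x)=I(x,0).
\end{equation}
(For the role of such corner holonomies in local classification, see \cite{GE}.)

Let $X$ be the blow-up of $S$ at $s$ and $D$ the exceptional divisor. Choose $o\in D$, $o_1\in X\setminus D$, and rational functions $x,y$ which are local coordinates at $o$ with $D=\{y=0\}$. A high power $L$ of an ample line bundle has a section $\sigma$, with $\sigma(o)\neq0$, such that:
\begin{itemize}
\item for every vector field $v$ which is polynomial of degree $\le5$ in $(x,y)$, $\sigma v$ is a holomorphic section of $TX\otimes L$ with zero 1-jet at $o_1$;
\item for every $z\ne o,o_1$, the sections of $TX\otimes L$ realize simultaneously arbitrary 1-jets at $o$ and $z$ and arbitrary 3-jets at $o_1$.
\end{itemize}
Let $\mathcal V$ be the affine space of the sections $\sigma v$ of $TX\otimes L$ which have zero 1-jet at $o_1$ and for which $v$ is radial at $o$. All these data, together with local coordinates at $o_1$ and affine coordinates $\tau=(\tau_i)$ on $\mathcal V$, are defined over a finitely generated ring $A_0\subset\mathbb C$. An element of $\mathcal V$, or its foliation $\F$, is {\bf generic} if its coordinates are algebraically independent over $A_0$. We fix one.

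\stat{Lemma 1.} The coefficients of the quadratic and cubic parts of $\sigma v$ at $o_1$ are algebraically independent. Every zero $z\neq o,o_1$ lies outside $D$ and is non-degenerate, and its ratio of eigenvalues is transcendental over the field generated by these coefficients.

\proof The first assertion follows from the choice of $L$. The pairs formed by an element of $\mathcal V$ and one of its zeros make an affine bundle over $X\setminus\{o,o_1\}$, irreducible and of the same dimension as $\mathcal V$. Hence $(\sigma v,z)$ is a generic point of it. On this bundle the point $z$, the linear part at $z$ and the coefficients at $o_1$ vary independently. \qed

\vspace{0.1in}
The curve $D$ is not invariant, as $a(0,0)$ is not identically zero on $\mathcal V$. So $\F$, seen on $S$, is singular at $s$.

\stat{Proof of Theorem 1.} A formal equivalence lifts to the blow-ups $X$ and $\tilde X$. The lift $\Theta$ induces an isomorphism $D\to\tilde D$ of projective lines, and $\tF$ is radial at $\tilde o=\Theta(o)$. We may choose rational local coordinates $(\tilde x,\tilde y)$ at $\tilde o$ in which $\Theta$ is tangent to the identity and $\Theta(x,0)=(x,0)$. Then $\tilde I\circ\Theta=I$, so $\tilde h=h$.

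By Theorem 2, the fields $\mathbb C(X)$ and $\mathbb C(\tilde X)$ have a common finite extension on which the two foliations coincide. We may take it Galois over $\mathbb C(\tilde X)$. Let $\Sigma$ be a model of it and $\pi:\Sigma\dashrightarrow X$ the induced map. The Galois group preserves $\pi^*\F$, so by Theorem 3 it preserves $\pi$. Thus $\pi$ descends to $\tilde X$. \qed

\section{\bf Reduction Modulo $p$}

\subsection{The primes}

We place ourselves in the situation of Theorem 2; objects attached to $\tF$ carry a tilde. Choose a finitely generated ring $A\subset\mathbb C$ over which all the data are defined, the surfaces are smooth and the coordinates are \'etale at $o$ and $\tilde o$. After localizing, $A$ is smooth over $\mathbb Z$, flat over $A_0[\tau]$, and contains the Taylor coefficients of the radial fields $v$ and $\tilde v$.

For each large integer $q$ we fix, by Dirichlet's theorem, a prime
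$$
p>q^3,\qquad p\equiv-1 \pmod{q(q+1)}.
$$
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $q\to\infty$, and $c,c',\dots$ are positive constants independent of $q$.

Let $k$ be an algebraic closure of the residue field of $A$ at a minimal prime over $p$. Let $W$ be the ring of Witt vectors of $k$, and $K=W[1/p]$. By smoothness, $A\to k$ lifts to $A\to W$. We obtain radial fields $v,\tilde v$ over $W$ with $h=\tilde h$ in $K[[x]]$. By flatness, the $\tau_i$ remain algebraically independent over the algebraic closure $k_0\subset k$ of the image of $A_0$. Therefore {\it modulo $p$, the field $v$ can be specialized to any polynomial radial field of degree $\le5$.}

\subsection{The Cartier transform}

The Cartier operator $\Car$ sends closed 1-forms over $k$ to 1-forms. It is additive, its kernel consists of the exact forms, and
$$
\Car(g^p\eta)=g\,\Car\eta,\qquad \Car(g^{p-1}dg)=dg,\qquad (\Car\eta)(w)^p=\eta(w^p)-w^{p-1}(\eta(w)).
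$$
We also use the formula $(gw)^p\equiv g^pw^p \bmod w$, and Jacobson's formula $(w+\epsilon\nu)^p=w^p+\epsilon\,{\rm ad}(w)^{p-1}\nu+O(\epsilon^2)$. See \cite{K1,M-P}.

Let $w=\partial_x+a\partial_t$ with $a\in k[[x,t]]$. Then $w^p$ kills $x$ and commutes with $w$, so
\begin{equation}\label{psi}
w^p=\psi\,\partial_t,\qquad \psi=w^{p-1}(a),\qquad w(\psi)=a_t\psi .
\end{equation}
If $\psi\ne0$, the last equation says that $\omega/\psi$ is closed, a known fact \cite{M-P}. The form $\Car(\omega/\psi)$ takes the value $1$ on $w$ and defines the {\bf Cartier transform} of the foliation. Explicitly, when $b\ne 0$,
\begin{equation}\label{car}
\Car(\omega/\psi)=b\,(dt-a_1dx),\qquad b^p=-\partial_t^{p-1}(1/\psi),\qquad a_1=a-1/b .
\end{equation}
Let $\psi_1$ be the function (\ref{psi}) associated to $a_1$, and put $\mu=b\psi_1$. A subscript $E$ denotes restriction to $x=0$.

We call the foliation {\bf ordinary} if $a,\psi,b,a_1$ are units of $k[[x,t]]$. This means that $\psi(0)\neq0$ and that the foliation and its Cartier transform are transverse to both axes. The notion is thus symmetric in $x$ and $t$. Note that $b(0)^p$ is the coefficient of $t^{p-1}$ in $1/\psi_E$.

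\subsection{Three functions on the $p$-divisor}

Suppose that $w$ comes from a radial field $v$. In the coordinates $(x,y)$ we have
\begin{equation}\label{det}
\det(v,v^p)=x\,v(x)^{p+1}\psi=x^{p+2}\psi_E(y/x)+\text{terms of higher degree}.
\end{equation}
So $\psi_E$ is a polynomial of degree $\le p+2$, unchanged by transformations tangent to the identity.

A simple root $e$ of $\psi_E$ gives a branch $t=t_e(x)$ of $\{\psi=0\}$, which is invariant by (\ref{psi}). Since $w(\psi_t)=a_{tt}\psi$, on this branch $\psi_t=r^p$ for a unit $r\in k[[x]]$. We put
$$
\rho=r\,dx,\qquad f_0=\frac{\Car\rho}{\rho},\qquad f_1=\frac{df_0}{\rho},\qquad f_2=\frac{df_1}{\rho},\qquad f=(f_0,f_1,f_2).
$$
These objects do not depend on coordinates. Indeed, for any generator $w$ and any transverse field $\nu$, write $w^p\equiv\psi\nu \bmod w$; the condition $\rho(w)^p=\nu(\psi)$ on the branch is independent of both choices. Note also that $f$ can be computed from $\psi(x,t)$ alone, and that multiplying $\psi$ by a constant multiplies each $f_i$ by a constant.

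Let $\Delta\subset X_k$ be the union of the components through $o$ of the zero divisor of $v\wedge v^p$. If $\psi_E$ has $p+2$ distinct roots, the branches of $\Delta$ at $o$ are the ones above. Then $r$ and the $f_i$ are rational functions on the normalization $N$ of $\Delta$, which may be disconnected. The next lemma applies to $\tF$ as well.

\stat{Lemma 2.} If $\psi_E$ has $p+2$ distinct roots, the polar divisors of $x,y,f_0,f_1,f_2$ on $N$ have degree $O(p)$.

\proof The local expressions of $\sigma v\wedge(\sigma v)^p$ define a section of $K_X^{-1}\otimes L^{p+1}$, so $\deg\Delta=O(p)$. This settles $x$ and $y$. The polar divisor of $\psi_t=\partial_tw^{p-1}(a)$ on $X_k$ has degree $O(p)$. Hence $r^p$ has $O(p^2)$ poles on $N$, and $r$ has $O(p)$ zeros.

Next we bound the zeros of $dx$. At $P\in N$, with local parameter $u$, a local expression of $\sigma v$ induces a derivation $\delta=\varphi(u)\,d/du$. It preserves the completed local ring of $\Delta$, but $\varphi$ may have a pole, say of order $n_P>0$. That ring contains $u^m$ for all $m\ge c_P$, where $c_P$ is the exponent of the conductor. Choose $m\in[c_P,c_P+p-1]$ so that none of the numbers $m-j(n_P+1)$, $0\le j\le p-2$, is divisible by $p$. Then $\delta^{p-1}(u^m)$ has order $m-(p-1)(n_P+1)$, which must be $\ge 0$. Thus $(p-1)n_P\le c_P$. By the adjunction formula $\sum c_P=O(p^2)$, so $\sum n_P=O(p)$.

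Now $dx/du=\delta(x)/\varphi$, and $\delta(x)$ is the local expression of a fixed rational section of $L$. So $dx$, and therefore $\rho$, has $O(p)$ zeros. The poles of $\Car\rho$ are bounded by those of $\rho$, so the poles of $f_0$ are bounded by the zeros of $\rho$. The bounds for $f_1$ and $f_2$ follow. \qed

\section{\bf Four Models}

Here is all that we need to know about the generic foliation modulo $p$.

\stat{Lemma 3.} For $q$ large, the reduction of $\F$ has the following properties.
\begin{itemize}
\item[(a)] $\psi_E$ has $p+2$ distinct roots, all conjugate over $k_0(\tau)$.
\item[(b)] The foliation and its Cartier transform are ordinary.
\item[(c)] A nonzero polynomial of the form $\psi_E\,\mu_E^p\,z^{p^2}$, with $z\in k((t))$, has degree at least $p^3-O(p^2)$.
\item[(d)] The image by $f$ of each component of $N$ is a curve of degree $\ge cp$ in $k^3$ which lies on no surface of degree $\le cq$.
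\end{itemize}

Each property is checked on a polynomial model.

\subsection{Proof of (a) and (b)}

Take $v=(1-x)(1-y)R+\epsilon_1(1-y)x^2\partial_y-\epsilon_2(1-x)y^2\partial_x$. To first order in $(\epsilon_1,\epsilon_2)$,
$$
a=\frac{\epsilon_1}{1-x}+\frac{\epsilon_2t^3}{1-xt},\qquad \psi_E=(\partial_x^{p-1}a)_E=-\epsilon_1-\epsilon_2t^{p+2}.
$$
So the generic $\psi_E\in k_0[\tau][t]$ has degree $p+2$. A factorization into two factors of positive degree in $t$ would give one for $\epsilon_1+\epsilon_2t^{p+2}$, on taking the terms of lowest order in $\epsilon$. Hence $\psi_E$ is irreducible over $k_0(\tau)$. It is separable because its degree is prime to $p$.

Property (b) is open. The field $v=(1+x)R+\lambda x(x+y)\partial_y$, with $\lambda\notin\mathbb F_p$, gives the foliation $\frac{dt}{1+t}-\lambda\frac{dx}{1+x}=0$. Here $\psi(0)=\lambda^p-\lambda$, and the Cartier transform is obtained by replacing $\lambda$ with $\lambda^{1/p}$. Both are ordinary.

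\subsection{Proof of (c)}

Since $\mu_E\in k(t)$, the series $z$ is rational. An identity $P=\psi_E\mu_E^pz^{p^2}$ can be specialized along any place of the field of constants, after scaling each factor to have Gauss norm one, and $\deg P$ does not increase. So it suffices to treat the limit $\epsilon\to0$ of
$$
v=(1-x)(1-y)R+\epsilon\,y(x-y)(2-x-y)\partial_x .
$$
Here $a=-\epsilon\,t^2(1-t)\left(\frac1{1-x}+\frac1{1-xt}\right)+O(\epsilon^2)$, so $\psi=\epsilon F+O(\epsilon^2)$ with
$$
F=\frac{t(1-t)(\kappa^p-t)}{(x-1)^p},\qquad \kappa=\frac{t(x-1)}{1-xt}.
$$
Decompose $1/F$ in partial fractions in $t$, treating $p$-th powers as constants. Then (\ref{car}) gives $b=\epsilon^{-1/p}(B+\cdots)$, where
$$
B=\frac{(x-1)(\kappa_1-\kappa)}{t(1-t)\kappa(1-\kappa)},\qquad \kappa_1=\frac{\kappa^p(1-t)}{\kappa^p-t}.
$$
Hence $a_1=-\epsilon^{1/p}(1/B+\cdots)$, and the limit of $\mu$ is $-B\,\partial_x^{p-1}(1/B)$. From $\kappa_x=\kappa(\kappa+1)/(x-1)$ we get
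$$
\frac1B=t(1-t)\left(\frac{2}{1+\kappa_1}\,\frac{\kappa_x}{\kappa+1}+\frac{\kappa_1-1}{1+\kappa_1}\,\frac{\kappa_x}{\kappa-\kappa_1}\right).
$$
As $\partial_x\kappa_1=0$ and $-\partial_x^{p-1}(g_x/g)=(g_x/g)^p$, the limit of $\mu$ is
$$
t(1-t)\,B\left(\frac{\kappa_x}{(\kappa+1)(\kappa-\kappa_1)}\right)^pG,\qquad G=(\kappa+1)^p-2(1+\kappa_1)^{p-1}.
$$

On $E$ we have $\kappa=-t$ and $\kappa_1=t^{p-1}(1-t)/(t^{p-1}+1)$. Counting poles, $G_E$ has $(p-1)^2+p$ zeros in $k$. At these points $1+\kappa_1\neq0$, since otherwise $t=1$ and $\kappa_1=0$. Moreover $G_E'=2(1+\kappa_1)^{p-2}\kappa_1'$, and $\kappa_1'$ is nonzero of degree $O(p)$. So $G_E$ has $p^2-O(p)$ simple zeros. At all but $O(p)$ of them, the multiplicity of $P$ is congruent to $p$ modulo $p^2$, and so is at least $p$. This proves (c).

\subsection{Proof of (d)}

The dimension of the space spanned by the monomials of degree $\le m$ in $f_0,f_1,f_2$ can only drop under specialization. Also, a simple root of a specialization of $\psi_E$ lifts, together with its branch, by Hensel's lemma. In view of (a), it is therefore enough to verify (d) for one smooth branch of one limit of constant multiples of $\psi$. Put
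$$
d=\frac{p+1}{q+1},\qquad l=qd,\qquad n=1+\frac{p+1}q,\qquad\text{so that}\quad ln=dp+p+1 .
$$

\noindent{\bf Step 1: a trinomial limit.} Let $\gamma$ be a parameter, and set
$$
u=1+x,\qquad z=\frac t{1+\gamma t},\qquad \theta=z\partial_z=(t+\gamma t^2)\partial_t,\qquad w_0=u\partial_u+l\theta .
$$
We consider the foliation of $w_0+\epsilon g\theta$, where
$$
g=\gamma^{1-p}\,t-\gamma^{1-p+n}\,ut-\frac{\gamma^{-l}}{z(1-\gamma u)} .
$$
To first order in $\epsilon$, it comes from a polynomial radial field of degree $\le5$. Indeed, in the coordinates $(x,y)$ we have $xw_0=uR+ly(x+\gamma y)\partial_y$ and
$$
\frac{x\,\theta}z=(x+\gamma y)^2\partial_y,\qquad xt\,\theta\equiv-\frac{uy(x+\gamma y)}{u+l(x+\gamma y)}\,\partial_x \bmod w_0,
$$
and it remains to clear denominators.

Since $w_0^p=w_0$, Jacobson's formula gives $u^p\psi\,\partial_t=-\epsilon\,\Pi(g)\,\theta+O(\epsilon^2)$, with $\Pi=1-w_0^{p-1}$. This operator keeps the monomials $u^iz^j$ with $i+lj\equiv0 \bmod p$ and kills the others. Expanding $t=z/(1-\gamma z)$ and $1/(1-\gamma u)$, we find
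$$
\Pi(g)=t^p-ut^pz^{-n}-\frac{u^l}{z(1-\gamma u)^p}.
$$
Letting $\epsilon\to0$ and then $\gamma\to0$, the limit of $-\psi/\epsilon$ is
$$
\Psi=u^{-p}\,t^{p+1}\left(1-ut^{-n}-u^lt^{-p-1}\right).
$$

\noindent{\bf Step 2: the form $\rho$.} With a parameter $s$ and $\xi=s^d$, put
$$
t=s(1-\xi)^{-q},\qquad u=s^n(1-\xi)^{-q-1}.
$$
Then $ut^{-n}=(1-\xi)^p$ and $u^lt^{-p-1}=\xi^p$, so $\Psi=0$. Along this curve
$$
\Psi_t=\left(\frac{t\,(q+1-\xi)}{qu}\right)^p,\qquad \frac{du}u=\frac{q+1-\xi}{q(1-\xi)}\,\frac{ds}s .
$$
The equation $u=1$ has $p+1$ roots $s$, counted with multiplicity, of which at most $2d<p+1$ satisfy $\xi=q+1$. Any other one gives a simple root of $\Psi_E$, whose branch is our curve. Write $\sim$ for equality up to a nonzero constant. Using $s^{p+1}=\xi^{q+1}$, we obtain
$$
\rho\sim\frac{(q+1-\xi)^2}{(1-\xi)^{q+1}}\,ds\sim s^{-p}\,\frac{(q+1-\xi)^2\xi^q}{(1-\xi)^{q+1}}\,d\xi .
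$$
The form multiplying $s^{-p}$ has poles only at $\xi=1$ and $\xi=\infty$, of orders less than $p$. Its residue at $1$ is $\pm q(q+1)/2\neq0$. Thus $\Car\rho\sim s^{-1}d\xi/(1-\xi)$, and
$$
f_0\sim\frac{\xi\,(1-\xi)^q}{s^2(q+1-\xi)^2},\qquad f_i=s^{-1}t^{-i-1}R_i(\xi)\quad(i=0,1,2),
$$
where the $R_i$ are rational functions of degree $O(1)$.

\vspace{0.1in}
\noindent{\bf Step 3: the image curve.} The function $f_0f_2/f_1^2=R_0R_2/R_1^2$ equals $5/2$ at $\xi=q+1$, where $\rho$ has a double zero and $f_0$ a double pole. It equals $(d-3)/(d-2)$ at $s=0$. These values differ since $p\nmid4q+1$. So this function is not constant, and $\xi$ has degree $O(1)$ over $k(f)$. Both $t$ and $s$ lie in $k(\xi,f_0,f_1)$, so $s\mapsto f$ has degree $O(1)$ onto its image. As $f_0$ has at least $qd\ge p/2$ zeros, the image has degree $\ge cp$.

Finally, let $Q\ne0$ be a polynomial of degree $m\le cq$. Group its monomials according to the powers of $s$ and $t$ that they produce:
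$$
Q(f)=\sum_{i,j}s^{-i-j}(1-\xi)^{qj}R_{ij}(\xi),\qquad i+j\le4m .
$$
Each $R_{ij}$ is a monomial in $R_0,R_1,R_2$ times a polynomial in $R_0R_2/R_1^2$. So the $R_{ij}$ have degree $O(m)$ and are not all zero. For $c$ small we have $4m<d$, and the distinct powers $s^{-i-j}$ are independent over $k(\xi)$. Nonzero terms with the same $i+j$ have distinct orders at $\xi=1$, again because $m\le cq$. Hence $Q(f)\neq0$, and Lemma 3 is proved. \qed

\section{\bf Lifting Frobenius}

In this section we consider foliations $w=\partial_x+a\partial_t$ with $a\in W[[x,t]]$. We call them ordinary when their reduction is, and $\psi,b,a_1$ refer to the reduction.

\stat{Lemma 4.} If two such foliations have the same holonomy and one of them is ordinary, then so is the other, and they have the same value of $\psi(0)$.

\proof In (\ref{int}), the terms with $j<p$ have coefficients in $W$. For $i<p$ we have $p/(p+i)!\equiv-1/i!$. Therefore
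\begin{equation}\label{polar}
pI\equiv x^p\,\psi_E(I) \pmod{p,\ x^{2p}}.
\end{equation}
Set $t=0$. As $h'(0)=-a(0)$ is a unit, $h$ determines $\psi_E$ modulo $t^p$, hence $\psi(0)$ and $b(0)$. The remaining transversality is read in the same way from $h^{-1}$, by exchanging the axes. \qed

\stat{Lemma 5.} For an ordinary foliation there are a map
$$
\Phi=\big(x^p+p\alpha(x),\ t^p+p\beta(x,t)\big),\qquad \alpha(0)=\beta(x,0)=0,
$$
and a form $\omega^+=dt-a^+dx$, all with coefficients in $W$, such that
$$
\Phi^*\omega^+=p\,\upsilon\,\omega,\qquad\text{with}\quad \upsilon\equiv\frac1{\psi b^p},\quad a^+(x^p,t^p)\equiv a_1^p \pmod p .
$$

\proof By (\ref{car}), modulo $p$ we have $\omega/(\psi b^p)=t^{p-1}dt-a_1^px^{p-1}dx+dG$ with $G(0)=0$. Since $a_1$ is a unit, every series vanishing at $0$ can be written as $\beta-a_1^p\alpha$, with $\alpha$ and $\beta$ as in the statement. Doing this for $G$, we obtain the required congruences and a solution modulo $p$ of
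$$
t^{p-1}a+w(\beta)-a^+(\Phi)\,\big(x^{p-1}+w(\alpha)\big)=0 .
$$
We must lift this solution to $W$. Adding $p^j(\dot\alpha,\dot\beta,\dot a)$ to $(\alpha,\beta,a^+)$ changes the left side, modulo $p^{j+1}$, by
$$
p^j\left[w(\dot\beta-a_1^p\dot\alpha-g\alpha)-g\,x^{p-1}\right],\qquad g=\dot a(x^p,t^p).
$$
So it suffices to see that $x^{p-1}$ and the image of $w$ generate $k[[x,t]]$ over $k[[x^p,t^p]]$. By Nakayama's lemma we may work modulo $(x^p,t^p)$.

Let $J$ be the sum of the first $p$ terms of $I$. The $x^iJ^j$ with $0\le i,j<p$ form a basis, and $w(J)=-x^{p-1}\psi_E(t)$. So the image of $w$ contains $x^iJ^j$ for $i\le p-2$, and $x^{p-1}\psi_E\,t^j$ for $j\le p-2$. The element $x^{p-1}$ supplies the missing dimension, because the coefficient of $t^{p-1}$ in $1/\psi_E$ is not zero. \qed

\vspace{0.1in}
Let $V(x)$ and $U(t)$ be the restrictions of $\Phi$ to the axes. If $I^+$ and $h^+$ are associated to $\omega^+$, then
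$$
I^+\circ\Phi=U\circ I,\qquad h^+\circ V=U\circ h .
$$

\stat{Lemma 6.} For two ordinary foliations with the same holonomy, the data of Lemma 5 can be chosen so that $\tilde U=U$, $\tilde V=V$, and consequently $\tilde h^+=h^+$.

\proof Start with any choices, and let $\varpi^{p-1}=p$. The coefficient of $x^j$ in $h^+$ lies in $W/j!$. Hence
$$
G(\xi,\zeta)=\varpi^{-p}\big(U(\varpi\zeta)-h^+(V(\varpi\xi))\big)
$$
has integral coefficients and converges on the closed unit bidisc over $\overline K$. At the origin, Lemma 5 gives $\beta_t\equiv\upsilon$ and $a_1^p\alpha'\equiv\upsilon a$. So the reduction of $G$ is
$$
\big(\zeta+a_1(0)\xi\big)^p+\upsilon(0)\big(\zeta+a(0)\xi\big).
$$
The two linear forms are independent, since $a-a_1=1/b$. By Weierstrass preparation, $\{G=0\}$ is a graph over a closed disc. Its germ at the origin is the curve $t=h(x)$, on which $\tilde G$ also vanishes. Therefore $\tilde G$ vanishes on all of $\{G=0\}$.

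For each $|\xi|\le1$, the equation $G=0$ has $p$ distinct roots $\zeta$. At the $p$ points $t=\varpi\zeta$, both $U$ and $\tilde U$ are thus constant. By Weierstrass division, $\tilde U=\sum_{j<p}t^j\chi_j(U)$, where the $\chi_j$ are series over $W$. It follows that for $j\ge1$ the series $\chi_j$ has infinitely many zeros, and so is zero. Hence $\tilde U=\chi_0(U)$, where $\chi_0$ fixes $0$ and is the identity modulo $p$.

By symmetry, $\tilde V=\chi(V)$ for a series $\chi$ of the same kind. We compose $\tilde\Phi$ with $(\chi^{-1},\chi_0^{-1})$ and transform $\tilde\omega^+$ accordingly. \qed

\vspace{0.1in}
We return to $\F$ and $\tF$.

\stat{Lemma 7.} There is $H\in tW[[t]]$ such that $p^{-2}d(H\circ I)$ and $p^{-2}d(H\circ\tilde I)$ have coefficients in $W$ modulo $x^{p^3}$. The series $\eta=H'/p^2$ satisfies $1/\eta\equiv\psi_E\,\mu_E^p\,z^{p^2} \bmod p$ for some unit $z\in k[[t]]$.

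\proof By Lemmas 3(b) and 4, both foliations are ordinary, so Lemma 6 applies. The reduction of $\omega^+$ is the Cartier transform of $\F$, with coefficients raised to the power $p$. It is therefore ordinary, and we may apply Lemmas 4 and 6 again, to $\omega^+$ and $\tilde\omega^+$.

Let $\Phi_2$ and $\tilde\Phi_2$ be the composites of the two steps, and $H$ their common restriction to $E$. Multiplying the two factors $\upsilon$, we find that $1/\eta$ reduces to $(\psi b^p\psi_1^p)_E$ times a $p^2$-th power, as required.

We have $H\circ I=I^{++}\circ\Phi_2$, and $d\Phi_2$ is divisible by $p^2$. By (\ref{int}), the partial derivatives of $I^{++}$ have the form $\sum_j g_j\,x^j/j!$ with $g_j\in W[[x,t]]$. The first component of $\Phi_2$ is $x^{p^2}+pg$ with $g\in xW[[x]]$, and
$$
\frac{(x^{p^2}+pg)^j}{j!}=\sum_{i}\frac{x^{ip^2}}{i!}\,\frac{(pg)^{j-i}}{(j-i)!}
$$
has coefficients in $W$ modulo $x^{p^3}$. The same argument applies to $\tilde I$. \qed

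\section{\bf A Conjugacy without Denominators}

\stat{Lemma 8.} There is a formal transformation $\phi$ of the $(x,y)$-plane, tangent to the identity and with coefficients in $W$, such that $\tilde I\circ\phi-I$ has order greater than $p^3/2$ in $x$.

\proof We change the coordinates of $\tilde v$ successively by transformations of this kind. They restrict to the identity on $E$ and preserve the conclusion of Lemma 7. Suppose that
$$
\tilde I=I+\vartheta(t)\,x^n+O(x^{n+1}),\qquad 1\le n\le p^3/2 .
$$
Then $\tilde a=a-n\vartheta\,x^{n-1}+\cdots$. Hence $\det(v,\tilde v)$ begins with $-n\vartheta(y/x)\,x^{n+2}$, so $n\vartheta\in W[t]$ and $\deg\vartheta\le n+2$. Comparing the coefficients of $x^n\,dt$ in Lemma 7, we get
\begin{equation}\label{key}
(\eta\vartheta)'\in W[[t]].
\end{equation}

For a homogeneous map $Y=(Y_1,Y_2)$ of degree $n+1$, put $Y^\flat=Y_2(1,t)-tY_1(1,t)$. Composing with ${\rm id}+Y$ adds $Y^\flat$ to $\vartheta$, and $Y^\flat$ is an arbitrary polynomial of degree $\le n+2$. So we can remove $\vartheta$ whenever $\vartheta\in W[t]$, and in particular when $p\nmid n$.

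Assume $p\mid n$. We claim that $p\vartheta\in W[t]$. This is clear unless $p^2\mid n$. In that case (\ref{key}) shows that the reduction of $p^2\eta\vartheta$ is a series in $t^{p^2}$. So the reduction of $p^2\vartheta$ is a polynomial of the form $\psi_E\mu_E^pz^{p^2}$. Its degree is at most $p^3/2+2$, so it vanishes by Lemma 3(c). This proves the claim.

By (\ref{key}) again, $p\vartheta\equiv\psi_E\,m^p \bmod p$ for some $m\in k(t)$. By Lemma 3(a), $m$ is a polynomial of degree $\le n/p-1$.

If $n=p$, then $m$ is constant, and $p\vartheta\equiv\tilde\psi_E-\psi_E$ by (\ref{polar}). This vanishes at $t=0$, by Lemma 4 and (\ref{det}). So $m=0$ and $\vartheta\in W[t]$.

If $n\ge2p$, we slide along the leaves. Let $M$ be a homogeneous polynomial over $W$ which lifts $-x^{n/p-1}m(y/x)$. The flow of $\tilde v$ at time $\log(1+M)$ is the transformation $\Lambda$ given by
$$
g\circ\Lambda=\sum_{j\ge0}\frac{M^j}{j!}\ \tilde v(\tilde v-1)\cdots(\tilde v-j+1)\,g .
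$$
It has coefficients in $K$, is tangent to the identity, and satisfies $\tilde I\circ\Lambda=\tilde I$. Let $\m=(x,y)$, and take $g=x$ or $g=y$. Since $\tilde v$ is radial, $(\tilde v-1)\cdots(\tilde v-j+1)$ maps $\m$ into $\m^j$, so the $j$-th term has order $\ge jn/p$. Thus:
\begin{itemize}
\item the terms with $j<p$ have coefficients in $W$;
\item the terms with $j>p$ lie in $\m^{n+2}$;
\item $p$ times the term with $j=p$ has coefficients in $W$, and reduces to $-M^p(\tilde v^p-\tilde v)g$.
\end{itemize}
Modulo $p$, the field $\tilde v^p-\tilde v=(\tilde v-1)\cdots(\tilde v-p)$ has order $\ge p+1$. By (\ref{det}), its part $Z$ of degree $p+1$ satisfies $Z^\flat=\tilde\psi_E=\psi_E$. Therefore $\Lambda\equiv\Lambda_0+Y/p \bmod \m^{n+2}$, where $\Lambda_0$ and $Y$ have coefficients in $W$, $Y$ is homogeneous of degree $n+1$, and $Y^\flat\equiv\psi_Em^p$. Composing with $\Lambda_0$ replaces $\vartheta$ by $\vartheta-Y^\flat/p\in W[t]$, which we then remove. \qed

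\section{\bf Proof of Theorem 2}

We reduce $\phi$ modulo $p$ and use it to regard $(x,y)$ as formal coordinates at $\tilde o$. The algebraic coordinates of $\tilde X$ are then $(\tilde x,\tilde y)=\phi(x,y)$.

By Lemma 8 and (\ref{psi}), $\tilde\psi$ and $\psi$ agree to order $p^3/2-p$ in $x$. In particular $\tilde\psi_E=\psi_E$, and Lemma 2 holds for both foliations. Each root $e$ marks a point on $N$ and a point on $\tilde N$, with local parameter $x$. Passing from $\psi$ to $r$ divides the order of agreement by $p$, and so does applying $\Car$. Hence, at every marked point,
\begin{equation}\label{contact}
{\rm ord}_x(\tilde t_e-t_e)\ge p/3,\qquad {\rm ord}_x(\tilde f-f)\ge p/3 .
\end{equation}

\subsection{Identifying the $p$-divisors}

By Lemmas 2 and 3(d), $N$ has $O(1)$ components. We fix one, $N_0$, with at least $c'p$ marked points, and from now on we only consider these points. Let $\Gamma\subset k^3$ be the closure of $f(N_0)$. Its degree $\delta$ satisfies $cp\le\delta=O(p)$.

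\vspace{0.1in}
\noindent{\bf Step 1: equations of degree $o(p)$.} We argue as in the classical theory of space curves. The polynomials of degree $\le m$ span on $\Gamma$ a space of dimension at most $m\delta+1$. Let $Q_1$ be a polynomial of least degree $m_1$ vanishing on $\Gamma$. It is irreducible, and $cq\le m_1=O(\sqrt p)$. By minimality, and since $m_1<p$, the surface $Q_1=0$ is smooth at the generic point of $\Gamma$.

For $m\ge m_1$, the polynomials of degree $\le m$ span modulo $Q_1$ a space of dimension at least $m_1m^2/6$. So some $Q_2\notin(Q_1)$ of degree at most
$$
m_2=\max\big(m_1,\lceil12\delta/m_1\rceil\big)=o(p)
$$
vanishes on $\Gamma$. By B\'ezout's theorem, its order along $\Gamma$ on the surface $Q_1=0$ is at most $m_1m_2/\delta=O(1)$. One of the tangent fields $(\partial_iQ_1)\partial_j-(\partial_jQ_1)\partial_i$ is generically transverse to $\Gamma$. Applying it to $Q_2$ a bounded number of times, we make this order equal to one, and the degree remains $o(p)$.

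Now $dQ_1\wedge dQ_2\not\equiv0$ on $\Gamma$. Also $df_0=f_1\rho\ne0$, because $\Gamma$ is not planar. So the Jacobian $J$ of $(Q_1,Q_2)$ with respect to the last two variables does not vanish identically on $\Gamma$.

\vspace{0.1in}
\noindent{\bf Step 2: exact agreement.} The functions $Q_i(\tilde f)$ have $o(p^2)$ poles on $\tilde N$. By (\ref{contact}), they vanish to order $\ge p/3$ at our marked points. So the components of $\tilde N$ on which they are not both identically zero contain only $o(p)$ of these points. Likewise $J(f)$ and $f_1$ have $o(p^2)$ zeros on $N_0$. Discarding $o(p)$ marked points, we may thus assume that at the remaining ones
$$
Q_1(\tilde f)=Q_2(\tilde f)=0,\qquad {\rm ord}_xJ(f)\le p/100,\qquad {\rm ord}_x\,df_0/dx\le p/100 .
$$

At such a point, Newton's lemma gives a series $\varphi(x)$ with $\tilde f_0\circ\varphi=f_0$ and ${\rm ord}_x(\varphi-x)\ge p/4$. Write $\tilde f\circ\varphi=f+(0,\varepsilon_1,\varepsilon_2)$, so that $\varepsilon=(\varepsilon_1,\varepsilon_2)$ has order $\ge p/4$. Taylor's formula for $Q_1$ and $Q_2$ gives $J(f)\,\varepsilon=O(\varepsilon^2)$. This forces $\varepsilon=0$.

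Thus the formal branch $(x,\varphi(x))$ lies in the algebraic curve $\{f=\tilde f\}\subset N_0\times\tilde N$. Let $Y$ be the normalization of the union of the components containing these branches. Since $\delta\ge cp$, Lemma 2 shows that $N_0$ has degree $O(1)$ over $\Gamma$, and so does the union of the components of $\tilde N$ which dominate $\Gamma$. Hence both projections of $Y$ have degree $O(1)$. To sum up:
\begin{itemize}
\item the functions $x,y,\tilde x,\tilde y$ have $O(p)$ poles on $Y$;
\item $Y$ has at least $c''p$ marked points, corresponding to distinct roots $e$, at which $x$ is a local parameter and $(\tilde x,\tilde y)-\phi(x,y)$ has order $\ge p/4$.
\end{itemize}

\subsection{From the curves to the surfaces}

Let $\phi_1$ be the first component of $\phi$, and let $m$ be a large integer independent of $q$. There are more than $m^3/6$ monomials of degree $\le m$ in three variables. So there is a polynomial $Q\neq0$ of degree $\le m$ such that
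$$
G(x,y)=Q\big(x,y,\phi_1(x,y)\big)
$$
has order at least $m^{3/2}/2$. The function $Q(x,y,\tilde x)$ has $O(mp)$ poles on $Y$, and for $q$ large it vanishes to order at least $m^{3/2}/2$ at each marked point. The components of $Y$ where it is not identically zero therefore contain $O(p/\sqrt m)$ marked points. We fix $m$ so that this is less than $c''p/2$.

Then $G$ vanishes to order $\ge p/4$ along at least $c''p/2$ smooth branches with distinct tangents. Looking at its initial form, we conclude that
$$
{\rm ord}\,G\ge\min(p/4,\ c''p/2).
$$
The same argument applies to the second component of $\phi$.

Finally, let $\Omega$ be the ultraproduct of the countable fields $k$ with respect to a non-principal ultrafilter on the integers $q$. It is algebraically closed, has the cardinality of the continuum, and contains $A$. Hence it is isomorphic to $\mathbb C$ over $A$. Taken coefficient by coefficient, the maps $\phi$ define a formal transformation over $\Omega$, tangent to the identity. It conjugates $\F$ and $\tF$ exactly, by Lemma 8. The polynomials $Q$ have bounded degree, so they define a nonzero polynomial over $\Omega$, and $Q(x,y,\phi_1)=0$ because ${\rm ord}\,G\to\infty$. So both components of the conjugacy are algebraic. \qed

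\section{\bf Proof of Theorem 3}

Let $\hat X$ be the blow-up of $X$ at $o$ and $o_1$, and let $\ell$ be the exceptional divisor over $o_1$. By Lemma 1, $\ell$ is invariant and carries three non-degenerate singularities. After a linear change at $o_1$, we have blow-up coordinates $(z,t)$ with $\ell=\{z=0\}$ in which these singularities are $t=0,1,\infty$. The foliation is generated by
$$
w=\partial_t+\big(g_1(t)z+g_2(t)z^2+\cdots\big)\partial_z,\qquad g_1=\frac{\lambda_0}t+\frac{\lambda_1}{t-1}.
$$
The Camacho--Sad indices of $\ell$ are $\lambda_0$, $\lambda_1$ and $\lambda_\infty=-1-\lambda_0-\lambda_1$, with $\lambda_0,\lambda_1$ algebraically independent. Every other separatrix of a singularity of $\hat X$ has index $1/\lambda_i$, or an index transcendental over $\mathbb Q(\lambda_0,\lambda_1)$.

\vspace{0.1in}
\noindent{\bf Step 1: the two maps agree on a curve over $\ell$.} To an invariant curve $C$ of a foliation, given generically by $z=0$, one associates the rational 1-form $\theta_C$ on $C$ defined by $\theta_C(w)=w(z)/z$. It is well defined up to logarithmic differentials of rational functions. Its residues modulo $\mathbb Z$ are the indices of the smooth branches of $C$.

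On a smooth model of $\Sigma$, choose an irreducible curve $C$ which $\pi_1$ maps onto $\ell$. On a suitable blow-up of $\hat X$, the image $\ell'=\pi_2(C)$ is a curve. Both $C$ and $\ell'$ are invariant. If $e_i$ is the ramification index of $\pi_i$ along $C$, then $\pi_1^*\theta_\ell/e_1$ and $\pi_2^*\theta_{\ell'}/e_2$ have the same residues as $\theta_C$, modulo $\mathbb Q$.

So for each $i$, the curve $\ell'$ has an index in $\mathbb Q^*\lambda_i+\mathbb Q$. It cannot be contracted in $\hat X$, for then all its indices would lie in a field $\mathbb Q(\lambda)$. The only separatrix in $\hat X$ with index in $\mathbb Q^*\lambda_i+\mathbb Q$ is the germ of $\ell$ at $t=i$. Hence $\ell'=\ell$.

Put $t_j=t\circ\pi_j$. Comparing residues on the normalization of $C$, we find $t_1^*(i)/e_1=t_2^*(i)/e_2$ as divisors, for $i=0,1,\infty$. Therefore, on $C$,
$$
\frac{dt_1}{e_1t_1}=\frac{dt_2}{e_2t_2},\qquad \frac{dt_1}{e_1(t_1-1)}=\frac{dt_2}{e_2(t_2-1)} .
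$$
Dividing, we get $t_1=t_2$ on $C$, and then $e_1=e_2$.

\vspace{0.1in}
\noindent{\bf Step 2: they differ by a motion along the leaves.} We complete along $C$ and use $\pi_1$ as a chart. Then $\pi_2$ is given by Puiseux series in $z$ over a finite extension $F$ of $\mathbb C(t)$:
$$
z_2=u_1z+\cdots,\qquad t_2=t+\xi,\qquad u_1\ne0,\quad {\rm ord}_z\,\xi>0 .
$$
Following the flow of $w$ from $(z_2,t_2)$ for time $-\xi$, we reach a point $(Z,t)$ with $Z=\sum_{\nu\ge1}u_\nu z^\nu$. Since the foliation is preserved, $w(Z)=\sum_jg_jZ^j$.

The coefficient of $z$ in this equation shows that $u_1$ is constant. For $\nu\ne1$, the equation
\begin{equation}\label{hom}
u_\nu'+(\nu-1)g_1u_\nu=0
\end{equation}
has no nonzero algebraic solution. Hence $u_\nu=0$ for $1<\nu<2$, and then $u_2'+g_1u_2=(u_1^2-u_1)g_2$. If $u_1\ne1$, taking traces gives a rational solution of $u'+g_1u=g_2$.

For a fixed quadratic part at $o_1$, the existence of such a solution is a linear condition on the cubic part, on which $g_2$ depends linearly. This condition is not trivial. Indeed, a suitable quadratic multiple of the radial field gives $g_2=1$. A rational solution of $u'+g_1u=1$ would be a polynomial vanishing at $0$ and $1$, which is impossible by looking at the leading term. As the cubic part is generic, $u_1=1$. The first nonzero coefficient of $Z-z$ would now satisfy (\ref{hom}). So $Z=z$, that is,
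\begin{equation}\label{flow}
z_2=\sum_{j\ge0}\frac{\xi^j}{j!}\,w^j(z).
\end{equation}

\noindent{\bf Step 3: this motion is trivial.} Suppose that $\xi=\xi_0z^\nu+\cdots$ with $\xi_0\ne0$. The series $z_2$ and $\xi$ are algebraic, so by Eisenstein's theorem their coefficients lie in a finitely generated ring $B\subset F$. We enlarge $B$ so that it contains $\xi_0^{-1}$ and a ring $A'[t,1/t(t-1)]$, with $A'\subset\mathbb C$, to which all the $g_j$ belong.

For a prime $p$, write $w^p(z)=\kappa_pz+\cdots$. The terms of (\ref{flow}) with $j>p$ do not contribute to the coefficient of $z^{p\nu+1}$, and those with $j<p$ have denominators prime to $p$. Hence $\kappa_p\in pB$. On the other hand,
$$
\kappa_p\equiv g_1^p+\partial_t^{p-1}g_1\equiv\frac{\lambda_0^p-\lambda_0}{t^p}+\frac{\lambda_1^p-\lambda_1}{(t-1)^p}\pmod p .
$$
For almost all $p$, the elements $\lambda_0,\lambda_1,t$ remain algebraically independent in $B/pB$, so this is not zero. This contradiction shows that $\xi=0$, and (\ref{flow}) gives $\pi_2=\pi_1$. \qed

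\end{document}
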